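\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\per}{\operatorname{per}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Zero hypersurfaces under repeated differentiation]{Dynamics of zero hypersurfaces under repeated differentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider polynomials $P_n$ of degree $n$ in $d$ complex variables whose zero hypersurfaces have a limit distribution, and differentiate $P_n$ about $t_jn$ times in the $j$-th variable. We determine the limit distribution of the resulting zeroes, for all times and without any symmetry. Its potential is a minimax over the $d$-dimensional cycles on which Cauchy's formula can be written. We prove this for every deterministic sequence whose initial limit has a density in $L^p_{\loc}$, $p>2d$, for products of independent affine forms under a logarithmic moment condition, and for Gaussian polynomials. In the random cases we also find the limit of the common zeroes of up to $d$ independent copies. The main tool is a lower bound for saddle point integrals with a plurisubharmonic phase, valid in any dimension. It also shows that Cauchy's estimates for mixed derivatives are exponentially sharp, and it gives a strong law of large numbers for permanents of complex random matrices of bounded rank.
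\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $P_n$ be a polynomial of degree at most $n$ in the complex variables $w_1,\ldots,w_d$. We identify its zero hypersurface with the current of integration
$$
[P_n=0]=dd^c\log|P_n|,\qquad dd^c=\tfrac i\pi\partial\bar\partial .
$$
For $d=1$ this is the counting measure of the zeroes. Suppose that $\frac1n[P_n=0]$ converges to $dd^cU$ for some plurisubharmonic function $U$. Throughout the paper, $\alpha_n$ are multi-indices with
$$
\frac{\alpha_n}{n}\longrightarrow t=(t_1,\ldots,t_d),\qquad t_1,\ldots,t_d>0,
$$
and $|t|=t_1+\ldots+t_d$. For $|t|<1$, we ask whether the zeroes of $\partial^{\alpha_n}P_n$ have a limit distribution, whether it is determined by $U$ and $t$, and how to compute it.

For $d=1$ this problem was raised by Steinerberger~\cite{St}, O'Rourke and Steinerberger~\cite{OS} and Feng and Yao~\cite{FY}. Hoskins and Kabluchko~\cite{HK} obtained a formula in the rotationally invariant case by passing to polynomials with independent coefficients, and conjectured that it holds for i.i.d.\ zeroes. They also suggested that independence is not essential, and that without symmetry a zero at $z$ still moves with velocity $-1/G_t(z)$, where $G_t$ is the Cauchy transform of the zeroes at time $t$. The conjecture on rotationally invariant i.i.d.\ zeroes was proved, under logarithmic moment assumptions, by O'Rourke~\cite{OR} and by Jalowy~\cite{Ja}. The latter also treats some non-symmetric laws, subject to a uniqueness condition. Derivatives of order $o(n)$ were settled by Zhu~\cite{Zh}. For deterministic polynomials, B{\o}gvad, H\"agg and Shapiro~\cite{BHS} treated powers of a fixed polynomial, Hall and Perales~\cite{HP} a class with asymptotically radial zeroes, and Mart\'inez-Finkelshtein and Rakhmanov~\cite{MR} the Cauchy transform away from the zeroes. Transport maps for independent coefficients are studied in~\cite{HHJK}.

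All of these works concern one variable. Our subject is the case $d\ge2$, for which we know of no earlier result, although the statements below allow $d=1$. In several variables there are no individual zeroes to follow and a generic polynomial has no linear factors. Moreover, $d$ different flows act at the same time.

\subsection{Deterministic polynomials}
The answer is given by
\begin{equation}\label{eq:Ut}
U_t(z)=\inf_{\Gamma}\ \max_{\omega\in\Gamma}\Big(U(z+\omega)-\sum_{j=1}^d t_j\log|\omega_j|\Big).
\end{equation}
Here $\Gamma$ runs through all $d$-cycles in $(\C\setminus\{0\})^d$, with complex coefficients, that are homologous to the torus $|\omega_1|=\ldots=|\omega_d|=1$. In Section~\ref{sec:det} we prove that
$$
\frac1n\,[\partial^{\alpha_n}P_n=0]\longrightarrow dd^cU_t
$$
for \emph{every} sequence $P_n$ as above, provided that $U-\log(1+\|w\|)$ is bounded and $\Delta U\in L^p_{\loc}$ for some $p>2d$; see Theorem~\ref{thm:main}. There is no restriction to small times. In the same section we show that $U_t$ obeys a $d$-dimensional form of the velocity law of~\cite{HK}. We also show that \eqref{eq:Ut} is the exact growth rate of the largest $\alpha_n$-th Taylor coefficient of a polynomial bounded by $e^{nU}$.

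\subsection{Random polynomials}
The analogue of a polynomial with i.i.d.\ zeroes is a product of i.i.d.\ affine forms. In Section~\ref{sec:random} we prove that such products and Gaussian polynomials both follow~\eqref{eq:Ut} almost surely, even when the initial distribution is singular. The common zeroes of the derivatives of $d$ independent copies are points, and they are distributed according to the Monge--Amp\`ere measure $(dd^cU_t)^d$. Section~\ref{sec:examples} contains cases in which this measure is explicit. In Section~\ref{sec:perm} we apply the same method to permanents.

\subsection{Remark on the method}
Cauchy's formula gives the upper bound corresponding to~\eqref{eq:Ut} at once. The difficulty is to exclude cancellation in a $d$-dimensional integral when only the approximate modulus of the integrand is known. This is done in Theorem~\ref{thm:saddle}.

Several ingredients come from elsewhere. Minimax heights of homology classes are used for coefficients of rational functions by Pemantle and Wilson~\cite{PW}, and as critical value selectors by Viterbo~\cite{Vi}. Our use of the Hessian of a plurisubharmonic function goes back to Andreotti and Frankel~\cite{AF}. Lemma~\ref{lem:fourier} is an elementary form of Sj\"ostrand's Fourier inversion along good contours~\cite{Sj}. In Section~\ref{sec:random} we use the interpolation formula of Chung and Yao~\cite{CY}, martingale concentration as in~\cite{Ja}, and an induction on the codimension as in Bloom and Levenberg~\cite{BL}.

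\section{Zeroes of repeated partial derivatives}\label{sec:det}

We write $D^\alpha f=\partial^\alpha f/\alpha!$ and $x\cdot y=\sum_jx_jy_j$. Quotients of vectors are taken coordinatewise, $\|\cdot\|$ is the Euclidean norm, and $\rho(w)=\frac12\log(1+\|w\|^2)$.

We use Hartogs' lemma in the following form~\cite[Section~3.2]{Ho}. A locally uniformly upper bounded sequence of plurisubharmonic functions on a domain has a subsequence which tends to $-\infty$ locally uniformly or converges in $L^1_{\loc}$ to a plurisubharmonic function. If $u_n\to u$ in $L^1_{\loc}$, $K$ is compact and $g$ is continuous, then $\limsup_n\max_K(u_n-g)\le\max_K(u-g)$.

\subsection{The PDE approach}
This subsection is heuristic. Suppose that $\frac1n\log|D^{\alpha_n}P_n|\to U_t$, and put
$$
G_t=2\Big(\frac{\partial U_t}{\partial z_1},\ldots,\frac{\partial U_t}{\partial z_d}\Big),\qquad
G=2\Big(\frac{\partial U}{\partial w_1},\ldots,\frac{\partial U}{\partial w_d}\Big).
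$$
One more derivative in the $j$-th variable should multiply $D^{\alpha_n}P_n$ by roughly $G_{t,j}/t_j$. This suggests the system
\begin{equation}\label{eq:pde}
\frac{\partial U_t}{\partial t_j}=\log\frac{|G_{t,j}|}{t_j},\qquad j=1,\ldots,d,
\end{equation}
whose characteristics are
\begin{equation}\label{eq:char}
z=w-\frac{t}{G(w)},\qquad G_t(z)=G(w).
\end{equation}
For $d=1$ this is the velocity law of~\cite{OS,HK}. Several characteristics may arrive at the same $z$, and the system does not say which one to use.

\subsection{Approach based on Cauchy's formula}
Let $Y$ be a complex manifold of dimension $m\geq1$ and let $\gamma\in H_m(Y;\C)$ be non-zero. Let $\varphi:Y\to\R$ be a continuous \emph{exhaustion}, meaning that all sets $\{\varphi\le c\}$ are compact. Define
$$
c_\gamma(\varphi)=\inf_{\Gamma\in\gamma}\max_\Gamma\varphi ,
$$
where $\Gamma$ is a smooth singular cycle and the maximum is taken over its support. This number is finite, and $|c_\gamma(\varphi)-c_\gamma(\tilde\varphi)|\le\sup|\varphi-\tilde\varphi|$.

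Now let $X=(\C\setminus\{0\})^d$ and let $\gamma$ be the class of the unit torus. Suppose that $U$ is continuous and that
\begin{equation}\label{eq:growth}
U(w)\ge\tau\log(1+\|w\|)-C\qquad\text{for some }\tau>|t|.
\end{equation}
Put $\varphi_z(\omega)=U(z+\omega)-\sum_jt_j\log|\omega_j|$. For $z$ in a compact set,
$$
\varphi_z(\omega)\ge(\tau-|t|)\log(1+\|\omega\|)+\sum_jt_j\log\frac{1+\|\omega\|}{|\omega_j|}-C' .
$$
Thus $\varphi_z$ is an exhaustion of $X$ and $U_t(z)=c_\gamma(\varphi_z)$. Nearly optimal cycles stay in a fixed compact subset of $X$ when $(z,t)$ varies slightly, so $U_t(z)$ is continuous in $(z,t)$.

Holomorphic $d$-forms on $X$ are closed. Hence, for every entire $f$ and every $\Gamma\in\gamma$,
\begin{equation}\label{eq:cauchy}
D^\alpha f(z)=\frac1{(2\pi i)^d}\int_\Gamma\frac{f(z+\omega)}{\omega^\alpha}\,\frac{d\omega_1\wedge\ldots\wedge d\omega_d}{\omega_1\cdots\omega_d}.
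\end{equation}
A compact set of points $z$ is covered by finitely many open sets, on each of which a single cycle is nearly optimal. Therefore
\begin{equation}\label{eq:upper}
|f_n|\le e^{n(U+o(1))}\quad\Longrightarrow\quad|D^{\alpha_n}f_n|\le e^{n(U_t+o(1))},
\end{equation}
where both bounds are locally uniform. Our main result says that this estimate is attained.

\begin{theorem}\label{thm:main}
Let $f_n$ be entire functions on $\C^d$ such that $\frac1n\log|f_n|\to U$ in $L^1_{\loc}$. Assume that the plurisubharmonic function $U$ satisfies~\eqref{eq:growth} and that $\Delta U\in L^p_{\loc}$ for some $p>2d$. Then
$$
\frac1n\log|D^{\alpha_n}f_n|\longrightarrow U_t\quad\text{in }L^1_{\loc}(\C^d).
$$
In particular, $U_t$ is plurisubharmonic and $\frac1n[\partial^{\alpha_n}f_n=0]\to dd^cU_t$.
\end{theorem}

By the Calder\'on--Zygmund estimate, such a $U$ belongs to $W^{2,p}_{\loc}$ and is therefore of class $C^1$.

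\begin{remark}
For polynomials it is enough to know the zeroes. Suppose that $\deg P_n\le n$, that $\frac1n[P_n=0]\to dd^cU$, and that $U-\rho$ is bounded. Multiply $P_n$ by a constant so that $\frac1n\log|P_n|$ and $U$ have the same mean over the unit ball. The functions $\frac1n\log|P_n|-\rho$ are then uniformly bounded above. Every limit of $\frac1n\log|P_n|$ differs from $U$ by a pluriharmonic function that is bounded above, hence constant, hence zero.
\end{remark}

\begin{remark}
Some regularity is needed. The polynomials $1+w_1^n+\ldots+w_d^n$ have the Lipschitz potential $U=\log\max(1,|w_1|,\ldots,|w_d|)$, and their mixed derivatives vanish identically. We do not know the weakest sufficient assumption for $d\geq 2$. The example also shows the obstacle to treating the variables one at a time: a minimax can switch between branches, so the intermediate potentials need not be $C^1$.
\end{remark}

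\subsection{A lower bound for saddle point integrals}
Theorem~\ref{thm:main} will be deduced from the following statement. In it, $y=(y_1,\ldots,y_N)$ are the coordinates of $\C^N$, and forms are measured in any fixed Hermitian metric.

\begin{theorem}\label{thm:saddle}
Let $Y\subset\C^N$ be a complex submanifold of dimension $m\ge1$, not necessarily closed, and let $0\neq\gamma\in H_m(Y;\C)$. Let $\varphi\in W^{2,p}_{\loc}(Y)$, $p>2m$, be a plurisubharmonic exhaustion. Let $\Omega_n$ be holomorphic $m$-forms on $Y$ with $\frac1n\log|\Omega_n|\to\varphi$ in $L^1_{\loc}$. Then, for every $\eps>0$,
$$
\liminf_{n\to\infty}\ \frac1n\log\max_{|\beta|\le\eps n}\Big|\int_\gamma y^\beta\,\Omega_n\Big|\ \ge\ c_\gamma(\varphi).
$$
\end{theorem}

We need two lemmas. A critical point of a $C^1$ function is called \emph{non-degenerate} if the gradient is differentiable there and its derivative is invertible. Such a point is isolated.

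\begin{lemma}\label{lem:cycle}
Let $\varphi$ be a $C^1$ exhaustion of $Y$ and let $c=c_\gamma(\varphi)$. Assume that all critical points $p_1,\ldots,p_k$ at level $c$ are non-degenerate and that $\varphi$ is plurisubharmonic near them. Then $\gamma$ contains a cycle $\sigma+\sum_ib_iD_i$ with the following properties.
\begin{itemize}
\item[(i)] We have $\varphi<c$ on $\sigma$, and at least one $b_i$ is non-zero.
\item[(ii)] If $b_i\ne0$, then $D_i=\{\zeta\in\R^m:\|\zeta\|\le r\}$ in a holomorphic chart $\zeta$ centred at $p_i$ whose components are affine functions of $y$, and
\begin{equation}\label{eq:quadratic}
\varphi-c\le-\tfrac14\|\Re\zeta\|^2+C\|\Im\zeta\|^2\qquad\text{for }\|\zeta\|\le2r .
\end{equation}
\end{itemize}
The radius $r$ may be taken as small as we like.
\end{lemma}

\begin{proof}
Put $A=\{\varphi<c\}$. Near $p_i$, use $m$ of the coordinates $y_j$ as a chart. After a real affine change we have coordinates $x=(x_-,x_+)$ in which
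$$
\varphi=c+Q+o(\|x\|^2),\qquad\nabla\varphi=\nabla Q+o(\|x\|),\qquad Q=\|x_+\|^2-\|x_-\|^2 .
$$
Let $N_i=\{\|x_-\|<\delta,\ \|x_+\|<\delta\}$, with $\delta$ so small that these sets are disjoint and the estimates below hold.

Take $x\in N_i\cap A$ and follow the path $(x_-,sx_+)$ as $s$ decreases from $1$ to $0$. Note that $x_-\ne0$. As long as $s\|x_+\|\ge\frac12\|x_-\|$, the expansion of $\nabla\varphi$ shows that $\varphi$ decreases. Afterwards, the expansion of $\varphi$ gives $\varphi<c$. So the pair $(N_i,N_i\cap A)$ deformation retracts onto the disc $N_i\cap\{x_+=0\}$ and this disc without its centre. Consequently $H_m(N_i,N_i\cap A)$ vanishes unless $E_-=\{x_+=0\}$ has real dimension $m$. In that case it is generated by any small closed disc $D_i\subset E_-$ centred at $p_i$.

Let $N=\bigcup N_i$, and let $N'$ be an open neighbourhood of $\{p_1,\ldots,p_k\}$ with compact closure in $N$. For small $\eps_0$, the compact set $K=\{|\varphi-c|\le\eps_0\}\setminus N'$ contains no critical point. Hence there is a smooth compactly supported vector field along which $\varphi$ never increases, and decreases at a rate at least $b>0$ on $K$. Choose $s>0$ so small that a trajectory of duration $s$ ending outside $N$ has not met $N'$. The time-$s$ flow maps $\{\varphi<c+\min(\eps_0,bs)\}$ into $A\cup N$. Thus $\gamma$ is represented in $A\cup N$.

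By excision, $H_m(A\cup N,A)=\bigoplus_iH_m(N_i,N_i\cap A)$. So $\gamma$ contains a cycle $\sigma+\sum b_iD_i$ with $\sigma$ in $A$. If all $b_i$ vanished, we would have $c_\gamma(\varphi)<c$. This proves (i).

The form $Q$ is a locally uniform limit of rescalings of $\varphi-c$, so it is plurisubharmonic. It is therefore not negative definite on any complex line, and $E_-\cap iE_-=\{0\}$. If $b_i\ne0$, then $E_-$ has dimension $m$, and we may choose complex linear coordinates $\zeta$ with $E_-=\R^m$ and $Q=-\|\zeta\|^2$ on $\R^m$. Then $Q\le-\frac12\|\Re\zeta\|^2+C\|\Im\zeta\|^2$, which gives~\eqref{eq:quadratic} for small $r$.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $F_n$ be holomorphic near the ball $\{\|\zeta\|\le2r\}\subset\C^m$. Assume that, uniformly on this ball,
$$
\tfrac1n\log|F_n(\zeta)|\le-\kappa\|\Re\zeta\|^2+C\|\Im\zeta\|^2+o(1),\qquad\kappa>0 .
$$
Let $D=\{\zeta\in\R^m:\|\zeta\|\le r\}$. Suppose that for some $\eps,\eta>0$ and all large $n$,
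\begin{equation}\label{eq:lowfreq}
\Big|\int_DF_n(\zeta)e^{-in\theta\cdot\zeta}\,d\zeta\Big|\le e^{-\eta n}\qquad\text{for all }\theta\in\R^m,\ \|\theta\|\le\eps .
\end{equation}
Then there are $\eta'>0$ and a complex neighbourhood of $0$ on which $|F_n|\le e^{-\eta'n}$ for all large $n$.
\end{lemma}

\begin{proof}
For $\|\theta\|>\eps$, translate $D$ by $-is\theta/\|\theta\|$, where $0<s<r$, and apply Stokes' theorem. The integrand is at most $e^{n(Cs^2-s\eps+o(1))}$ on the translated disc. It is at most $e^{n(Cs^2-\kappa r^2+o(1))}$ on the cylinder swept out by $\partial D$. For small fixed $s$ both exponents are negative. Together with~\eqref{eq:lowfreq}, this bounds the Fourier transform of $g_n=F_n\mathbf 1_D$ by $e^{-\eta_1n}$ on all of $\R^m$, for some $\eta_1>0$.

Let $k_\delta$ be the centred Gaussian density on $\R^m$ with covariance matrix $\delta^2I$. Fourier inversion gives $|g_n*k_\delta|\le C\delta^{-m}e^{-\eta_1n}$. By Cauchy's estimate on discs of radius $1/n$, both $|F_n|$ and $\|\nabla F_n\|$ are at most $e^{o(n)}$ on $D$. Hence $|g_n-g_n*k_\delta|\le\delta e^{o(n)}$ on $\frac12D$. Taking $\delta=e^{-\eta_1n/(m+1)}$, we find that $v_n=\frac1n\log|F_n|$ satisfies $v_n\le-\eta_2$ on $\frac12D$, for some $\eta_2>0$ and all large $n$.

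Let $r'=r/(2\sqrt m)$. Let $\varpi$ be the harmonic measure of the circle $|\zeta|=r'$ in the domain $\{|\zeta|<r'\}\setminus\R$, extended by $0$ to the real diameter. The $v_n$ are uniformly bounded above. Applying the two-constants theorem to one variable after another gives $v_n(\zeta)\le-\eta_2+C'\sum_j\varpi(\zeta_j)$ on the polydisc of radius $r'$. Since $\varpi(\zeta)\to0$ as $\zeta\to0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saddle}]
Put $c=c_\gamma(\varphi)$. Suppose that for some $\eta\in(0,\frac14)$, along a subsequence, all the integrals with $|\beta|\le\eps n$ are at most $e^{n(c-4\eta)}$ in modulus. By Hartogs' lemma, $|\Omega_n|\le e^{n(\varphi+o(1))}$ locally uniformly.

\vspace*{1mm}\noindent
\textit{Step 1: exponential test functions.} Integration over a fixed cycle gives $|\int_\gamma y^\beta\Omega_n|\le C^{n+|\beta|}$ for all $\beta$. Using this for $|\beta|>\eps n$, we find $R>1$ such that
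$$
\Big|\int_\gamma y^\beta\Omega_n\Big|\le R^{|\beta|}e^{n(c-4\eta)}\qquad\text{for all }\beta .
$$
For a polynomial $h=\sum h_\beta y^\beta$, put $\|h\|_R=\sum|h_\beta|R^{|\beta|}$. This norm is submultiplicative. Expanding the exponential, we get
\begin{equation}\label{eq:test}
\Big|\int_\gamma e^{nh}\Omega_n\Big|\le e^{n(c-3\eta)}\qquad\text{whenever }\|h\|_R\le\eta .
\end{equation}

\vspace*{1mm}\noindent
\textit{Step 2: reduction to non-degenerate critical points.} A continuous $W^{1,p}_{\loc}$ map between open subsets of $\R^{2m}$, with $p>2m$, is differentiable almost everywhere, maps null sets to null sets, and satisfies the area formula~\cite{MM}. So almost every value is attained only at points where the derivative exists and is invertible.

Consider a chart given by $m$ of the coordinates, say $y_1,\ldots,y_m$, and apply this fact to the gradient of $\varphi+\Re\sum_{j>m}\lambda_jy_j$. By Fubini's theorem, and since countably many such charts cover $Y$, all critical points of $\varphi+\Re(\lambda\cdot y)$ are non-degenerate for almost every $\lambda\in\C^N$.

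Let $\chi$ be a smooth compactly supported function with $\chi=1$ on $\{\varphi\le c+1\}$. Choose such a $\lambda$ so small that $h_1=\lambda\cdot y$ satisfies $\|h_1\|_R\le\eta/2$ and $|\chi h_1|\le\eta$. Replace $\varphi$ by $\varphi+\chi\Re h_1$, replace $\Omega_n$ by $e^{nh_1}\Omega_n$, and let $c$ denote the new minimax. It differs from the old one by at most $\eta$.

We have $\chi=1$ on an open set containing the new set $\{\varphi\le c\}$. On this open set, $\varphi$ is plurisubharmonic, is the limit of $\frac1n\log|\Omega_n|$, and has only non-degenerate critical points. Moreover, \eqref{eq:test} gives
\begin{equation}\label{eq:test2}
\Big|\int_\gamma e^{nh}\Omega_n\Big|\le e^{n(c-2\eta)}\qquad\text{whenever }\|h\|_R\le\eta/2 .
\end{equation}

\vspace*{1mm}\noindent
\textit{Step 3: isolating one saddle.} Take the cycle of Lemma~\ref{lem:cycle}, numbered so that $b_1\ne0$, and let $\zeta$ be the chart at $p_1$. Let $S$ be the union of the support of $\sigma$ and of the discs $D_i$ with $i\ge2$ and $b_i\neq0$. On $S$ we have $\varphi\le c$, with equality only at points $p_i$ with $i\ge2$.

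Choose a polynomial $h_2$ which vanishes to second order at $p_1$ and equals $-1$ at $p_2,\ldots,p_k$. For small $\delta>0$, the function $\psi=\varphi-c+\delta\Re h_2$ is negative on $S$. It also satisfies~\eqref{eq:quadratic} with $\frac18$ in place of $\frac14$ and a larger $C$. Fix such a $\delta$ with $\|\delta h_2\|_R\le\eta/4$, and write
$$
e^{-nc}e^{n\delta h_2}\Omega_n=F_n(\zeta)\,d\zeta\qquad\text{near }p_1 .
$$
For all sufficiently small $\theta\in\R^m$, we may take $h=\delta h_2-i\theta\cdot\zeta$ in~\eqref{eq:test2}. For these $\theta$, the function $\varphi-c+\Re h$ is bounded above on $S$ by a negative constant. After division by $e^{nc}$, both the whole integral and the part over $S$ are therefore exponentially small, uniformly in $\theta$. Since $b_1\ne0$, we obtain~\eqref{eq:lowfreq}.

By Lemma~\ref{lem:fourier}, $\frac1n\log|F_n|\le-\eta'$ near $0$. But $\frac1n\log|F_n|\to\psi$ in $L^1$ near $0$, and $\psi$ is continuous with $\psi(0)=0$. This is a contradiction.
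\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $u_n=\frac1n\log|D^{\alpha_n}f_n|$. By Hartogs' lemma and~\eqref{eq:upper}, every subsequence has a further subsequence with a limit $u\le U_t$, which is plurisubharmonic or identically $-\infty$. It suffices to show that $u=U_t$.

Suppose that $u(z)<U_t(z)$ for some $z$. By upper semicontinuity and Hartogs' lemma, there are $\eta>0$ and $r\in(0,1)$ such that, along the subsequence, $u_n\le U_t(z)-2\eta$ on the polydisc of radius $r$ around $z$. Since $D^\beta D^\alpha=\binom{\alpha+\beta}{\beta}D^{\alpha+\beta}$, Cauchy's estimate gives
$$
|D^{\alpha_n+\beta}f_n(z)|\le r^{-|\beta|}e^{n(U_t(z)-2\eta)}\le e^{n(U_t(z)-\eta)}\qquad\text{for }|\beta|\le\eps n,
$$
where $\eps=\eta/\log(1/r)$.

Embed $X$ in $\C^d$ by $y=1/\omega$. Let $\Omega_n$ be the form in~\eqref{eq:cauchy} with $f=f_n$ and $\alpha=\alpha_n$, including the constant factor. Then $\frac1n\log|\Omega_n|\to\varphi_z$ and $\int_\gamma y^\beta\Omega_n=D^{\alpha_n+\beta}f_n(z)$. The last display contradicts Theorem~\ref{thm:saddle}.
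\end{proof}

\subsection{Comparison to the PDE approach}
We now check that~\eqref{eq:Ut} selects one of the characteristics, and that the zero current is transported along it.

\begin{theorem}\label{thm:pde}
Let $U\in C^2(\C^d)$ be plurisubharmonic and satisfy~\eqref{eq:growth}. For almost every $z_0$ there is a neighbourhood of $(z_0,t)$ on which $U_t(z)$ is a $C^2$ solution of~\eqref{eq:pde}. On this neighbourhood, \eqref{eq:char} holds with a $C^1$ function $w=w(z,t)$, and for fixed $t$ we have $dd^cU_t=w^*(dd^cU)$.
\end{theorem}

\begin{proof}
A point $\omega=w-z$ is critical for $\varphi_z$ if and only if $G(w)=t/(w-z)$, that is, if and only if $z=\Phi(w):=w-t/G(w)$. The identity
$$
G_j(w)-\frac{t_j}{w_j-z_j}=\frac{G_j(w)}{w_j-z_j}\,(\Phi_j(w)-z_j)
$$
shows that the critical point is non-degenerate when the derivative of $\Phi$ at $w$ is invertible. By Sard's theorem, almost every $z_0$ is a regular value of $\Phi$.

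For such $z_0$, the finitely many critical points below the level $U_t(z_0)+1$ continue to $C^1$ functions $w^i(z,t)$. By compactness, nearby parameters have no other critical points at levels close to $U_t(z_0)$. The critical values $c_i(z,t)$ satisfy
$$
2\frac{\partial c_i}{\partial z_j}=\frac{t_j}{w_j^i-z_j}=G_j(w^i),\qquad\frac{\partial c_i}{\partial t_j}=-\log|w^i_j-z_j| .
$$
So each $c_i$ is a $C^2$ solution of~\eqref{eq:pde}. Distinct branches have distinct gradients in $z$, and hence their values agree only on a null set of $z$. By Lemma~\ref{lem:cycle}, $U_t(z)$ is always one of the $c_i$. Off the null set, continuity forces it to be locally a single branch.

Finally, $dz_j=dw_j+t_j\,dG_j/G_j^2$ for fixed $t$, so that
$$
2\partial U_t=\sum_jG_j(w)\,dz_j=w^*(2\partial U)+\sum_jt_j\frac{dG_j}{G_j}.
$$
The last sum is closed. Applying $d$ proves the last assertion.
\end{proof}

\subsection{Sharpness of Cauchy's estimates}
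Let $\cL$ be the class of plurisubharmonic $U$ such that $U-\rho$ extends continuously to the projective space $\PP^d$. Equivalently,
$$
\hat U(x_0,x_0w)=\log|x_0|+U(w)
$$
extends to a continuous plurisubharmonic function on $\C^{d+1}\setminus\{0\}$. Let $\cP_n$ be the space of polynomials of degree at most $n$, with the norm $\|Q\|_U=\sup_{\C^d}|Q|e^{-nU}$.

\begin{theorem}\label{thm:sharp}
Let $U\in\cL$ and $|t|<1$, and put
$$
M_n(z)=\sup\{|D^{\alpha_n}Q(z)|:Q\in\cP_n,\ \|Q\|_U\le1\}.
$$
Then $\frac1n\log M_n\to U_t$ locally uniformly. In particular, $U_t$ is plurisubharmonic.
\end{theorem}

\begin{remark}
If $K\subset\C^d$ is a regular compact set, its Siciak extremal function $U$ belongs to $\cL$, and $\|Q\|_U=\max_K|Q|$. So Theorem~\ref{thm:sharp} solves, on the exponential scale, the problem of the largest coefficient of a polynomial bounded on $K$. For an interval this is the classical problem of V.~A.~Markov.
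\end{remark}

\begin{lemma}\label{lem:approx}
Let $U\in\cL$ and $\eps>0$. There are $V\in\cL$ and $Q_n\in\cP_n$ such that $\hat V$ is smooth, $|V-U|\le\eps$, $\frac1n\log|Q_n|-V\to0$ in $L^1(\PP^d)$, and $\|Q_n\|_U\le e^{2\eps n}$ for large $n$.
\end{lemma}

\begin{proof}
Average $\hat U$ over the unitary group against a smooth probability density concentrated near the identity. Then take a convex combination with $\log\|x\|$ in which the latter has a small positive weight. The result $\hat V$ defines a smooth metric of positive curvature on $\mathcal O(1)$, and $|V-U|\le\eps$.

For any such metric there are sections $Q_n$ of $\mathcal O(n)$ whose zero currents, divided by $n$, converge to the curvature form~\cite[Theorem~1.1]{SZ}. After multiplying $Q_n$ by suitable constants we get the convergence in $L^1(\PP^d)$. The bound on the norm follows from Hartogs' lemma in the charts of $\PP^d$.
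\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bound is~\eqref{eq:upper}. For the lower bound take $V$ and $Q_n$ from Lemma~\ref{lem:approx}. Since $U$ is uniformly continuous on $\C^d$, there is $\delta>0$ such that $\|Q_n(\cdot+\omega)\|_U\le e^{3\eps n}$ for $\|\omega\|\le\delta$ and large $n$. Hence $\frac1n\log M_n(z)+3\eps$ is at least the mean of $\frac1n\log|D^{\alpha_n}Q_n|$ over the ball of radius $\delta$ around $z$. By Theorem~\ref{thm:main}, this mean converges locally uniformly to the mean of $V_t$. The latter is at least $V_t(z)\ge U_t(z)-\eps$. The last assertion follows because $\log M_n$ is plurisubharmonic.
\end{proof}

\section{Common zeroes of random polynomials}\label{sec:random}

\subsection{Two models}
We consider the following random elements $P_n$ of $\cP_n$.

\vspace*{2mm}\noindent
\textit{Independent hyperplanes.} Let $a,a_1,a_2,\ldots$ be i.i.d.\ unit vectors in $\C^{d+1}$ such that
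\begin{equation}\label{eq:moment}
\sup_{\|x\|=1}\E\big|\log|a\cdot x|\big|^p<\infty\qquad\text{for some }p>2d .
\end{equation}
Put
$$
\ell_k(w)=a_k\cdot(1,w),\qquad P_n=\ell_1\cdots\ell_n,\qquad U(w)=\E\log|\ell_1(w)| .
$$
By~\eqref{eq:moment}, the continuous functions $\E\log\max(|a\cdot x|,e^{-M})$ converge uniformly on the unit sphere to $\hat U(x)=\E\log|a\cdot x|$ as $M\to\infty$. Thus $U\in\cL$. Condition~\eqref{eq:moment} holds whenever $\Pr(|a\cdot x|\le s)\le Cs^\kappa$ for some $\kappa>0$, uniformly in the unit vector $x$. No density is required.

\vspace*{2mm}\noindent
\textit{Independent coefficients.} Let $U\in\cL$, and equip $\cP_n$ with a Hilbert norm which agrees with $\|\cdot\|_U$ up to factors $e^{o(n)}$. Let $P_n$ have i.i.d.\ standard complex Gaussian coordinates in an orthonormal basis. In this model $p>2d$ is arbitrary.

\begin{theorem}\label{thm:random}
Let $|t|<1$. In both models, for every $z\in\C^d$,
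$$
\frac1n\log|D^{\alpha_n}P_n(z)|\longrightarrow U_t(z)\qquad\text{almost surely}.
$$
Let $1\le k\le d$, and let $P_n^1,\ldots,P_n^k$ be independent copies of $P_n$. Almost surely, for large $n$, the equations $\partial^{\alpha_n}P_n^1=\ldots=\partial^{\alpha_n}P_n^k=0$ define an algebraic cycle $Z_n^k$ of codimension $k$ in $\C^d$, and
$$
\frac1{n^k}[Z_n^k]\longrightarrow(dd^cU_t)^k\qquad\text{as currents}.
$$
\end{theorem}

\subsection{Linear functionals}
The next proposition explains why the two models behave in the same way. We write $\|\Lambda\|$ for the norm of a linear functional on $(\cP_n,\|\cdot\|_U)$.

\begin{proposition}\label{prop:functional}
In both models, uniformly over all non-zero linear functionals $\Lambda$ on $\cP_n$,
\begin{align}
\big\|\log|\Lambda P_n|-\E\log|\Lambda P_n|\big\|_{L^p}&\le C\sqrt n,\label{eq:conc}\\
\E\log|\Lambda P_n|&=\log\|\Lambda\|+o(n).\label{eq:mean}
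\end{align}
\end{proposition}

\begin{proof}
In the Gaussian model, $\Lambda P_n$ is a standard Gaussian variable times the Hilbert norm of $\Lambda$, and both claims follow. We turn to hyperplanes.

\vspace*{1mm}\noindent
\textit{Concentration.} The quantity $L=\Lambda P_n$ is a multilinear form in $a_1,\ldots,a_n$. It is not the zero form, because products of affine forms span $\cP_n$. Write $L=v_k\cdot a_k$, where $v_k$ does not depend on $a_k$. By~\eqref{eq:moment}, the variable $\log|L|-\log\|v_k\|$ has conditional $p$-th moment at most $C$ on the event $v_k\ne0$. Some component of $v_k$ is a non-zero multilinear form in $n-1$ vectors. So induction on $n$ shows that $v_k\ne0$ almost surely and that $\log|L|\in L^p$.

In the martingale obtained by revealing $a_1,a_2,\ldots$ in turn, the term $\log\|v_k\|$ does not contribute to the $k$-th increment. The increments are therefore bounded in $L^p$, and Burkholder's inequality gives~\eqref{eq:conc}.

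\vspace*{1mm}\noindent
\textit{Upper bound for the mean.} Fix $\eps>0$. The uniform law of large numbers for the truncated logarithms $\log\max(|a\cdot x|,e^{-M})$ shows that
\begin{equation}\label{eq:supnorm}
\Pr\big(\|P_n\|_U\le e^{\eps n}\big)\longrightarrow1 .
\end{equation}
Together with~\eqref{eq:conc}, this gives $\E\log|L|\le\log\|\Lambda\|+\eps n+C\sqrt n$ for large $n$.

\vspace*{1mm}\noindent
\textit{Lower bound for the mean.} Take $n+d$ of the vectors $a_k$. By~\eqref{eq:moment}, any $d+1$ of them are almost surely linearly independent. For each $d$-element set $S\subset\{1,\ldots,n+d\}$, let $x_S$ be a unit vector with $a_k\cdot x_S=0$ for $k\in S$, chosen as a function of these $a_k$. Let $P_S=\prod_{k\notin S}\ell_k$, and denote homogenization in degree $n$ by a hat.

Then $\hat P_S(x_{S'})\ne0$ if and only if $S=S'$. The number of sets $S$ is $\binom{n+d}d=\dim\cP_n$. We obtain the Chung--Yao formula
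$$
Q=\sum_S\frac{\hat Q(x_S)}{\hat P_S(x_S)}\,P_S,\qquad Q\in\cP_n .
$$

Given $(a_k)_{k\in S}$, the variable $\log|\hat P_S(x_S)|$ is a sum of $n$ i.i.d.\ terms with mean $\hat U(x_S)$ and bounded $p$-th moments. Also, $P_S$ has the same law as $P_n$. So each of the inequalities
$$
\log|\hat P_S(x_S)|\ge n\hat U(x_S)-\eps n,\qquad\log|\Lambda P_S|\le\E\log|L|+\eps n
$$
fails with probability at most $C_\eps n^{-p/2}$. There are $O(n^d)$ sets $S$, and $p>2d$. For large $n$, some realization therefore satisfies all of these inequalities.

If $\|Q\|_U\le1$, then $|\hat Q(x_S)|\le e^{n\hat U(x_S)}$. Applying $\Lambda$ to the interpolation formula for this realization gives
$$
\|\Lambda\|\le\binom{n+d}d\exp\big(\E\log|L|+2\eps n\big).
$$
This completes the proof of~\eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Put $u_n=\frac1n\log|D^{\alpha_n}P_n|$. Apply Proposition~\ref{prop:functional} to $\Lambda Q=D^{\alpha_n}Q(z)$, whose norm is $M_n(z)$. By Theorem~\ref{thm:sharp},
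\begin{equation}\label{eq:two}
\E u_n\to U_t\ \text{ locally uniformly},\qquad\sup_z\|u_n(z)-\E u_n(z)\|_{L^p}\le Cn^{-1/2}.
\end{equation}
Since $p>2$, the Borel--Cantelli lemma proves the first claim.

For the second claim we use induction on $k$, starting from $Z_n^0=\C^d$. Let $k<d$ and $S_n=n^{-k}[Z_n^k]$, and let $u_n$ now be formed from $P_n^{k+1}$, which is independent of $S_n$. By B\'ezout's theorem, the trace measure $\nu_n$ of $S_n$ has deterministically bounded mass on each ball $B$. Conditioning on $S_n$ and using~\eqref{eq:two} and Minkowski's inequality, we get
$$
\E\Big(\int_B|u_n-\E u_n|\,d\nu_n\Big)^p\le C_Bn^{-p/2}.
$$
In particular, $\partial^{\alpha_n}P_n^{k+1}$ almost surely vanishes identically on no component of $Z_n^k$. The Poincar\'e--Lelong formula then gives $n^{-k-1}[Z_n^{k+1}]=dd^c(u_nS_n)$.

The same estimate, the Borel--Cantelli lemma and~\eqref{eq:two} show that $(u_n-U_t)S_n\to0$ almost surely. Since $U_t$ is continuous, the induction hypothesis gives $U_tS_n\to U_t(dd^cU_t)^k$. Applying $dd^c$ completes the induction.
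\end{proof}

\section{Explicitly solvable special cases}\label{sec:examples}

\subsection{Torus invariant potentials}
Let $U\in\cL$ depend only on $|w_1|,\ldots,|w_d|$, and let $|t|<1$. Define its \emph{profile} by
$$
v(x)=\sup_{s\in\R^d}\big(x\cdot s-U(e^{s_1},\ldots,e^{s_d})\big),\qquad x\in\Sigma=\{x_j\ge0,\ |x|\le1\},
$$
where $|x|=x_1+\ldots+x_d$. This function is bounded, convex and lower semicontinuous on a simplex, hence continuous.

We have $\|w^\beta\|_U=e^{nv(\beta/n)}$. By Cauchy's estimate on tori, the $\beta$-th coefficient of any $Q$ with $\|Q\|_U\le1$ is at most $e^{-nv(\beta/n)}$. So, up to a factor $\dim\cP_n$,
$$
M_n(z)\approx\max_\beta\binom{\alpha_n+\beta}{\beta}|z^\beta|\,e^{-nv((\alpha_n+\beta)/n)} .
$$
Stirling's formula and Theorem~\ref{thm:sharp} give
$$
U_t(z)=\max_{x\in(1-|t|)\Sigma}\Big(\sum_jx_j\log|z_j|-v_t(x)\Big),
$$
where
$$
v_t(x)=v(x+t)+\sum_j\big(x_j\log x_j+t_j\log t_j-(x_j+t_j)\log(x_j+t_j)\big).
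$$
The function $v_t$ is convex. For $d=1$ it is the profile found in~\cite{FY,HK}, up to an additive constant.

We now use the standard relation between the real and complex Monge--Amp\`ere operators; see~\cite{PR}. Under $(dd^cU_t)^d$, the arguments of the coordinates are uniform and independent of the moduli. The vector of moduli is the image of $d!$ times Lebesgue measure on $(1-|t|)\Sigma$ under the map $r_j(x,t)=\exp(\partial v_t(x)/\partial x_j)$. The total mass is $(1-|t|)^d$, as B\'ezout's theorem suggests. Differentiating $v_t$, and writing $r_j(x,0)=\exp(\partial v(x)/\partial x_j)$, we obtain
\begin{equation}\label{eq:radii}
\frac{r_j(x,t)}{x_j}=\frac{r_j(x+t,0)}{x_j+t_j},\qquad j=1,\ldots,d .
\end{equation}
This extends the relation between radial quantiles in~\cite{HK} to $d$ variables. The quantile function is replaced by the gradient of a convex function on the simplex.

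\subsection{Kac polynomials}
Let $P_n=\sum_{|\beta|\le n}\xi_\beta w^\beta$ with standard complex Gaussian $\xi_\beta$. This is the Gaussian model with $U=\log\max(1,|w_1|,\ldots,|w_d|)$ and $v=0$. At time $0$, the common zeroes of $d$ copies concentrate on the unit torus. By~\eqref{eq:radii}, $r_j=x_j/(x_j+t_j)$. So at time $t$ their moduli have the density
$$
d!\prod_{j=1}^d\frac{t_j}{(1-r_j)^2}\qquad\text{on}\quad\Big\{r\in(0,1)^d:\ \sum_{j=1}^d\frac{t_j}{1-r_j}<1\Big\}.
$$

\subsection{Uniform hyperplanes and determinants}
If $a$ is uniform on the unit sphere, then $U-\rho$ is constant and $r_j(x,0)=\sqrt{x_j/(1-|x|)}$. Hence
$$
r_j(x,t)=\frac{x_j}{\sqrt{(x_j+t_j)(1-|x|-|t|)}} .
$$

The same $U_t$, up to a constant, describes a model whose zero set is not a union of hyperplanes. Let $A_0,\ldots,A_d$ be independent $n\times n$ matrices with i.i.d.\ standard complex Gaussian entries, and put
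$$
P_n(w)=\frac1{\sqrt{n!}}\det(A_0+w_1A_1+\ldots+w_dA_d).
$$
For each $w$, the variable $\log|P_n(w)|-n\rho(w)$ has the law of $\log(|\det A_0|/\sqrt{n!})$. Since $|\det A_0|^2$ is distributed as a product of independent Gamma variables with parameters $1,\ldots,n$, this has $L^4$ norm $O(\log n)$. So $\frac1n\log|P_n|\to\rho$ in $L^1_{\loc}$ almost surely, and Theorem~\ref{thm:main} applies.

\subsection{Lines with random phases}
Let $d=2$, and let the coordinates of $\sqrt3\,a$ be independent and uniform on the unit circle. This law is singular. It satisfies~\eqref{eq:moment}, as one sees by conditioning on all phases except the one multiplying the largest $|x_j|$.

Up to a constant, $U$ is the Ronkin function of $1+w_1+w_2$. Consider a triangle with sides $1,r_1,r_2$. By~\cite{PR}, the gradient of $U$ in logarithmic coordinates is $(x_1,x_2)$, where $\pi x_j$ is the angle opposite to $r_j$. The law of sines and~\eqref{eq:radii} give
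$$
r_j(x,t)=\frac{x_j}{x_j+t_j}\cdot\frac{\sin\pi(x_j+t_j)}{\sin\pi(|x|+|t|)},\qquad j=1,2 .
$$

\section{Connection to permanents}\label{sec:perm}

Differentiating the form $\prod_{i\le n}(a_i\cdot x)$ once in each of the directions $b_1,\ldots,b_n$ gives the permanent of the matrix $(a_i\cdot b_j)$, whose rank is at most $d+1$. For matrices with positive entries, the exponential growth of the permanent is given by a convex minimization problem; see Gurvits~\cite{Gu}. For complex entries its terms can cancel, and we show that a minimax takes the place of the minimum.

Let $(a_i)$ and $(b_j)$ be independent sequences of i.i.d.\ unit vectors in $\C^{d+1}$, whose laws both satisfy~\eqref{eq:moment}. Put
$$
h(x)=\E\log|a_1\cdot x|,\qquad g(y)=\E\log|b_1\cdot y| .
$$
Let $Y=\{xy^T:x\cdot y=1\}$ be the manifold of idempotent matrices of rank one. It is closed in the space of matrices and has dimension $2d$. The function $\varphi(xy^T)=h(x)+g(y)$ is well defined and plurisubharmonic on $Y$. It differs from the logarithm of the matrix norm by a bounded function, so it is an exhaustion. Let $\gamma$ be the class of $\Gamma_0=\{x\bar x^T:\|x\|=1\}$, which is a copy of $\PP^d$.

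\begin{theorem}\label{thm:perm}
Almost surely,
$$
\lim_{n\to\infty}\frac1n\log\Big|\frac1{n!}\per(a_i\cdot b_j)_{i,j=1}^n\Big|=c_\gamma(\varphi).
$$
\end{theorem}

\begin{proof}
For homogeneous polynomials $P,Q$ of degree $n$, let $B_n(P,Q)$ be the mean of $P(x)Q(\bar x)$ over the unit sphere. This is a non-degenerate bilinear form. With $P_n=\prod_i(a_i\cdot x)$ and $Q_n=\prod_j(b_j\cdot y)$, Wick's formula gives
$$
\per(a_i\cdot b_j)_{i,j=1}^n=\frac{(n+d)!}{d!}\,B_n(P_n,Q_n).
$$
We use the norms $\|P\|=\sup|P|e^{-nh}$ and $\|Q\|=\sup|Q|e^{-ng}$.

\vspace*{1mm}\noindent
\textit{Reduction to the norm of $B_n$.} The proof of~\eqref{eq:conc} applies to any non-zero multilinear form, so $\log|B_n(P_n,Q_n)|$ differs from its mean by $o(n)$ almost surely. By~\eqref{eq:mean}, this mean equals $\E\log\|B_n(\cdot,Q_n)\|+o(n)$.

This is at most $\log\|B_n\|+o(n)$, by~\eqref{eq:supnorm} and the deterministic bound $\|Q_n\|\le C^n$. In the other direction, let $P^*$ be a unit vector with $\|B_n(P^*,\cdot)\|=\|B_n\|$. Using~\eqref{eq:mean} again,
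$$
\E\log\|B_n(\cdot,Q_n)\|\ge\E\log|B_n(P^*,Q_n)|=\log\|B_n\|+o(n).
$$
It remains to prove that $\frac1n\log\|B_n\|\to c:=c_\gamma(\varphi)$.

\vspace*{1mm}\noindent
\textit{Upper bound.} The manifold $Y$ is a conjugacy class of matrices. It carries a nowhere vanishing invariant holomorphic volume form $\Omega$, namely the $d$-th power of its Kirillov--Kostant form. The submanifold $\Gamma_0$ is totally real of dimension $2d$ and is an orbit of the unitary group. So we can normalize $\Omega$ to restrict to the invariant probability measure on $\Gamma_0$. Then $\gamma\ne0$ and
$$
B_n(P,Q)=\int_\gamma P(x)Q(y)\,\Omega .
$$
Integrating over a nearly optimal cycle gives $\|B_n\|\le e^{n(c+o(1))}$.

\vspace*{1mm}\noindent
\textit{Lower bound.} Fix $\eps\in(0,1)$. Lemma~\ref{lem:approx} provides smooth $\tilde h,\tilde g$ within $\eps$ of $h,g$. It also provides homogeneous polynomials $\tilde P_l,\tilde Q_l$ of degree $l$, with norms at most $e^{2\eps l}$, whose normalized logarithms converge to $\tilde h,\tilde g$.

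Apply Theorem~\ref{thm:saddle} to the forms $\tilde P_l\tilde Q_l\Omega$ and the phase $\tilde h+\tilde g$, whose minimax is at least $c-2\eps$. The coordinates on $Y$ are the products $x_iy_j$. So for every large $l$ there are monomials $x^\beta$ and $y^{\beta'}$ of a common degree $q\le\eps l$ with
$$
|B_{l+q}(x^\beta\tilde P_l,\,y^{\beta'}\tilde Q_l)|\ge e^{l(c-3\eps)} .
$$
Multiplication by a coordinate increases our norms by at most a constant factor. Hence $\|B_{l+q}\|\ge e^{l(c-O(\eps))}$.

Finally, $B_k(P,Q)=\sum_iB_{k+1}(x_iP,y_iQ)$, so $\|B_k\|\le C\|B_{k+1}\|$ for all $k$. Given $n$, take $l=\lfloor n/(1+\eps)\rfloor$. Then $0\le n-l-q\le\eps n+1$, and we get $\|B_n\|\ge e^{n(c-O(\eps))}$ for large $n$. The implied constants do not depend on $\eps$, and letting $\eps\to0$ completes the proof.
\end{proof}

\end{document}
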